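\documentclass{article}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Coulombian disorder in Charge Density Waves\\ at arbitrary pinning strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Unscreened charged impurities give a charge density wave the logarithmic phase
correlations of a smectic-A, provided that pinning is subdominant. We prove
this proviso for the elastic model at every temperature and every pinning
strength: pinning changes the mean square phase difference at distance $r$ by
$O((\ln\ln r)^3)$. We also prove that, where the smectic x-ray peak diverges,
pinning divides its weight at resolution $1/L$ by a factor at least of order
$\ln L/(\ln\ln L)^3$. For screened interactions we prove that the roughness
exponent vanishes in three dimensions.
\end{abstract}

\section{Introduction}

A charged impurity acts on an incommensurate charge density wave (CDW) in two
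ways. It compresses the wave (forward scattering) and it pins its phase
(backward scattering). Without screening the elasticity is non-local
\cite{efetov}. Rosso, Orignac, Chitra and Giamarchi \cite{rocg,orignac} showed
that forward scattering then produces logarithmic phase correlations, and an
x-ray peak like that of a smectic-A \cite{caille}. This describes the full
system only if pinning contributes less than a logarithm. Power counting does
not decide the matter, because pinning is marginal and its lowest order
contribution is itself a logarithm.

The replica variational method and the functional renormalization group
predict that pinning contributes $\ln\ln r$ to the mean square phase difference
\cite{cgl,rg}. For screened interactions they predict $\ln r$
\cite{bragg,fldw}. The first method is uncontrolled and the second is an
expansion at weak coupling. The proven upper bounds known to us are much
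weaker. For ground states with local elasticity, periodic disorder and fixed
boundary values, Dembin, Elboim, Hadas and Peled \cite{dehp} bound the mean
absolute displacement by $L^{1/4}$ in three dimensions and by $\ln L$ in the
marginal dimension four. For four-dimensional random field magnets with a
continuous symmetry, order is known to decay at least as an inverse power of
$\ln\ln L$ \cite{aw,dhp}. A bound of either kind would leave the smectic
logarithm undetermined.

Here we keep both types of scattering and use neither replicas nor a small
parameter. We bound the pinning contribution by $(\ln\ln r)^3$, so that the
coefficient of the smectic logarithm is exact however strong the pinning is.
This also holds for discrete dopants. For screened interactions we show that
the phase fluctuations grow more slowly than any power of $r$. We end with
the consequences for the x-ray spectrum and for doped blue bronze. As in
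\cite{rocg}, dislocations are excluded throughout.

\section{Pinned charge density wave with charged impurities}

We place the Hamiltonian of \cite{rocg}, including its backward scattering
term, on a periodic cubic lattice of unit spacing. There are $N$ sites
$r=(x,r_\perp)$, with $r_\perp=(y,z)$, and the chains run along $x$. With
$(a,b)=\sum_r a_rb_r$ and $\mathbf u(\phi)=(\cos\phi,\sin\phi)$,
\begin{gather}
H=\tfrac12(\phi,G^{-1}\phi)+(\eta,\phi)
  -\sum_r g_r\,h_r\cdot\mathbf u(\phi_r), \label{H}\\
G^{-1}(q)=c\left[\hat q_\perp^2+
  \frac{\hat q_x^2}{\xi_0^2(\hat q^2+\lambda^{-2})}\right],\qquad
\eta(q)=\frac{cQ}{\rho_0\xi_0^2}\,
  \frac{1-e^{iq_x}}{\hat q^2+\lambda^{-2}}\,\rho_{\rm imp}(q).\nonumber
\end{gather}
Here $\hat q_i=2\sin(q_i/2)$, $c$ is the transverse stiffness, $Q$ the CDW wave
vector, $\rho_0$ the electron density, $\xi_0$ the Coulomb length of
\cite{rocg} and $\lambda$ the screening length. Both $G^{-1}$ and $\eta$ are
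set to zero at $q=0$. Configurations that differ by a global shift of $2\pi$
are identified.

The $h_r\in\mathbb R^2$ are independent standard Gaussian vectors. The pairs
$(\rho_{\rm imp}(r),g_r)$ are independent of $h$ and of each other, and are
identically distributed. The variance of $\rho_{\rm imp}(r)$ is $D$, and
$0\le g_r\le g$. The model of \cite{rocg} has Gaussian $\rho_{\rm imp}$ and
$g_r=g$. Discrete dopants are described by $\rho_{\rm imp}\in\{0,1\}$ and
$g_r=g\rho_{\rm imp}(r)$.

Brackets denote the thermal average at temperature $T>0$ and a bar denotes the
disorder average. We write $\|X\|^2=\overline{|X|^2}$, with the Frobenius norm
for matrices. Positive constants $C,C_i,c_0$ may depend on the parameters in
(\ref{H}), and on $g$ only through an upper bound. They never depend on $T$,
$N$ or the length scale. Limits $N\to\infty$ are taken first, along any
convergent subsequence.

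Except in Section~\ref{screened} we take $\lambda=\infty$ and a lattice of size
$4^M\times2^M\times2^M$. Lengths and momenta are measured by
$[r]=\max(|r_\perp|,|x|^{1/2})$ and $[q]=\max(|q_\perp|,|q_x|^{1/2})$.
\emph{Shell $j$} is the set $2^{-j-1}<[q]\le2^{-j}$. It contains at most
$CN2^{-4j}$ momenta and is empty for $j>M$.

Following \cite{orignac}, put $\phi=\phi^F+\varphi$ with $\phi^F=-G\eta$. This
removes $\eta$ and rotates each $h_r$. The rotated vectors are again standard
Gaussian and independent of $(\rho_{\rm imp},g_r)$. Thus $\varphi$ is governed
by $H^P$, the Hamiltonian (\ref{H}) with $\eta=0$. Reflecting all the $h_r$
sends $\varphi$ to $-\varphi$ at fixed $\phi^F$, so cross terms vanish:
\begin{equation}
B(r)=\overline{\langle(\phi_r-\phi_0)^2\rangle}=B^F(r)+B^P(r),\qquad
B^P(r)=\overline{\langle(\varphi_r-\varphi_0)^2\rangle}.
\end{equation}
The forward part is the one computed in \cite{rocg,orignac}:
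\begin{equation}
B^F(r)=\frac2N\sum_{q\ne0}(1-\cos q\cdot r)\,\Sigma(q),\qquad
\Sigma(q)=\frac{DQ^2}{\rho_0^2}
\frac{\hat q_x^2}{\big(\hat q_x^2+\xi_0^2\hat q_\perp^2(\hat q^2+\lambda^{-2})\big)^2}.
\label{Sigma}
\end{equation}
For $\lambda=\infty$ we have $\Sigma\le C[q]^{-4}$. Since
$\int dq_x\,q_x^2/(q_x^2+a^2)^2=\pi/2a$, the integral of $\Sigma/(2\pi)^3$ over
shell $j$ is $2\kappa\ln2+O(4^{-j})$, where
\begin{equation}
\kappa=\frac{DQ^2}{16\pi\xi_0\rho_0^2}.
\end{equation}
After smoothing the shells, one integration by parts bounds the cosine term
by $C2^j/[r]$ when $2^j\le[r]$. The remaining shells contribute $O(1)$. Hence
$B^F=4\kappa\ln[r]+O(1)$.

Our main result is that, for $J=\lceil\log_2[r]\rceil\ge2$ and all $g$ and $T$,
\begin{equation}
0\le B^P(r)\le C\Big(T+\min\big\{(\ln J)^3,\ g\sqrt J\,\ln J\big\}\Big).
\label{main}
\end{equation}
The full correlation function is therefore\footnote{The formula for $B$ in
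\cite{rocg} is printed with $\kappa$ in place of $2\kappa$. The x-ray exponents
given there correspond to $2\kappa$.}
\begin{equation}
B(r)=2\kappa\ln\big(r_\perp^2+4\xi_0|x|\big)+O\big((\ln\ln[r])^3\big).
\label{full}
\end{equation}

\section{Bound on the backward scattering contribution}

We follow, scale by scale, the part of the free energy that responds to a rigid
rotation of the pinning phases in a box. Its density can only decrease as
boxes are merged. We show that it must decrease at a rate set by the square of
the variance of the pinning force. This is an inequality form of the marginal
renormalization flow.

Several ingredients are borrowed. The statistical tilt symmetry is that of
\cite{svbo}, and (\ref{chord}) below is a mean square form of the scaling
inequality of \cite{dehp}. Orthogonal expansions of the free energy over nested
boxes appear in \cite{chatterjee,su}. The derivation of (\ref{loss}) is
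modelled on the Bogoliubov and Schwartz--Soffer inequalities \cite{mermin,ss}.

\paragraph{Tilt symmetry and concavity.}
Let $F(h)=-T\ln\int d\varphi\,e^{-H^P/T}$. Gradients act on $h$, and
$\nabla_b$ is the gradient with respect to the $h_r$ with $r\in b$. All
derivatives of $F$ are bounded at fixed $N$ and $T$, and $|\nabla_rF|\le g$.
Let $R_s$ rotate each $h_r$ by the angle $s_r$. Shifting $\varphi$ by $s$ gives
\begin{equation}
F(R_sh)-\tfrac12(s,G^{-1}s)
=-T\ln\int d\varphi\;e^{-\{H^P(\varphi)+(G^{-1}s,\varphi)\}/T}.
\label{sts}
\end{equation}
The exponent is affine in $(h,s)$, so (\ref{sts}) is \emph{jointly concave} in
$(h,s)$.

The derivative of (\ref{sts}) at $s=0$ is the pinning force
$f=\langle G^{-1}\varphi\rangle$. The left side shows that $|f_r|\le g|h_r|$.
Since $\overline{F(R_sh)}$ does not depend on $s$, the second derivative shows
that the averaged thermal covariance of $\varphi$ is $TG$. With $S(q)$ the
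spectral density of $f$, we obtain
\begin{equation}
B^P(r)=\frac2N\sum_{q\neq0}(1-\cos q\cdot r)\big(TG+G^2S\big),\qquad
\frac1N\sum_qS(q)\le2g^2.
\label{BP}
\end{equation}

Fix a profile $s$ and a positive number $A\ge(s,G^{-1}s)$. Define
\[
F_t=F\circ R_{ts},\qquad Y_t=\partial_tF_t,\qquad
\sigma^2=\|Y_0\|^2=\frac1N\sum_q|s(q)|^2S(q),\qquad E=\frac{\sigma^2}A .
\]
Concavity gives $F_{\pm t}-F_0\le\pm tY_0+At^2/2$. For $t\ge0$ it follows that
$t|Y_0|\le At^2/2+\max_\pm|F_{\pm t}-F_0|$. Taking norms at $t=\sigma/A$ yields
\begin{equation}
E^2\le8\|\Delta\|^2,\qquad \Delta=F_t-F_0,\quad t=\sigma/A .
\label{chord}
\end{equation}

\paragraph{Mode expansion.}
Expand $F=\sum_\nu\hat F_\nu\psi_\nu(h)$ in products of orthonormal complex
Hermite polynomials. A mode $\nu$ assigns to each site a degree $n_r\ge0$ and an
integer angular momentum $m_r$, with $|m_r|\le n_r$. It transforms as
$\psi_\nu\circ R_s=e^{i(m,s)}\psi_\nu$. Let $w_\nu$ be the average of
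$|\hat F_\nu|^2$ over the $g_r$. These weights are translation invariant. For a
set $b$ of $|b|$ sites write $n_b=\sum_{r\in b}n_r$ and $m_b=\sum_{r\in b}m_r$.
Then
\begin{equation}
\begin{gathered}
\sum_\nu w_\nu n_b=\|\nabla_bF\|^2\le g^2|b|,\\
\sigma^2=\sum_\nu w_\nu(m,s)^2,\qquad
\|\Delta\|^2=\sum_\nu w_\nu|e^{it(m,s)}-1|^2 .
\end{gathered}
\label{modes}
\end{equation}

\paragraph{One profile per scale.}
Let $L=2^j$. A box of level $j$ is a translate of $V=[0,L^2)\times[0,L)^2$, so
$|V|=L^4$. For $2\le j\le M$ take
\[
s_r=\sin(\pi x/L^2)\,\sin(2\pi y/L)\,\sin(\pi z/L)
\]
in $V$, and $s=0$ outside. Since $\sum_ys=0$, $s$ is the lattice $y$-derivative
of a function supported in $V$ whose $x$-derivative is $O(1/L)$. Both terms of
$(s,G^{-1}s)$ are therefore $O(L^2)$, and we take $A=C_0L^2$. Put
$S_j=\sigma^2/|V|=C_0E/|V|^{1/2}$. Only modes with $n_V\ge1$ contribute to
$\Delta$, so $\|\Delta\|^2\le4g^2|V|$. By (\ref{chord}),
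\begin{equation}
S_j\le Cg,\qquad t\le C. \label{apriori}
\end{equation}

Treating $|q_\perp|\le|q_x|$ and $|q_\perp|>|q_x|$ separately gives
$G\le C(1+q_\perp^2/[q]^4)$. Hence $N^{-1}\sum G\le C$, and
$G^2\le C(1+L^6q_\perp^2)$ in shell $j$. In that shell we also have
$|s(q)|\ge c_0L^5|q_y|$. Using the symmetry between $y$ and $z$ in (\ref{BP}),
\begin{equation}
B^P(r)\le C\Big(T+g^2+\sum_{j=2}^MS_j\min(1,4^{J-j})\Big)
\le C\Big(T+g+\sum_{j=2}^JS_j\Big).
\label{reduce}
\end{equation}

\paragraph{Active boxes.}
Set $p=\lceil4\log_2J\rceil$. Call a box $b$ \emph{active} in the mode $\nu$ if
$m_b\ne0$. For a box $V$ of level $j\ge0$ define
\begin{equation}
\Psi_j=\frac1{|V|}\sum_{\nu:\,m_V\ne0}w_\nu\,\vartheta(n_V),\qquad
\vartheta(n)=p+\max\{0,\ln(2^p/n)\}.
\end{equation}
For $n\ge1$ the function $\vartheta$ is non-increasing and lies between $p$ and
$2p$. In particular $\Psi_j\le2pg^2$.

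For $j\ge p$, tile $V$ by boxes $b$ of level $j-p$, and let $a_\nu$ be the
number of active tiles. With $\delta_j=\Psi_{j-p}-\Psi_j$,
\[
|V|\,\delta_j=\sum_\nu w_\nu\Big\{\sum_{b\ \rm active}\vartheta(n_b)
-\mathbf 1_{m_V\ne0}\,\vartheta(n_V)\Big\}.
\]
The brace vanishes if $a_\nu=0$. It is at least $p(a_\nu-1)$ if $a_\nu\ge2$.
If $b$ is the only active tile, it equals $\vartheta(n_b)-\vartheta(n_V)\ge0$,
which is at least $1-n_b/n_V$ when $n_V\le2^p$. By (\ref{modes}), the modes with
$n_V>2^p$ have total weight at most $g^22^{-p}|V|$. Thus $\delta_j\ge0$ and
\begin{equation}
\begin{aligned}
W_1&=\sum_{a_\nu=1}w_\nu\Big(1-\frac{n_b}{n_V}\Big)
   \le|V|\,(\delta_j+g^22^{-p}),\\
W_2&=\sum_{a_\nu\ge2}w_\nu a_\nu\le\frac{2|V|\delta_j}{p},
\end{aligned}
\label{W}
\end{equation}
where $b$ in the first sum is the active tile.

Let $\bar s$ be constant on each tile, equal to the value of $s$ at its lowest
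corner. Then $|s-\bar s|\le\varepsilon=C2^{-p}$, so that
\begin{equation}
|(m,s)-(m,\bar s)|\le\varepsilon n_V. \label{freeze}
\end{equation}

\paragraph{The force is bounded by the loss of active boxes.}
We now show that
\begin{equation}
S_j^2\le C\,(\delta_j+g^2p\,2^{-p}),\qquad p\le j\le M. \label{loss}
\end{equation}
For $0\le\tau<1$, let $P_\tau$ replace $h$ inside $V$ by
$\sqrt\tau\,h+\sqrt{1-\tau}\,h'$ and average over an independent standard
Gaussian $h'$. It multiplies $\psi_\nu$ by $\tau^{n_V/2}$. Let $R_\alpha$ rotate
each tile $b$ rigidly by an angle $\alpha_b$, and let $\Pi$ be the average over
independent uniform $\alpha_b$. Denote by $\Delta^b$ the part of $\Delta$ in
which $b$ is the only active tile. Denote by $F^{(2)}$ the part of $F$ with
$a_\nu\ge2$. At fixed disorder and fixed $\tau$, define the following functions
of $\alpha$:
\begin{align*}
\zeta&=P_\tau\nabla_V(\Delta\circ R_\alpha), &
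X&=-\int_0^tdt'\,P_\tau\nabla_V^2(F_{t'}\circ R_\alpha),\\
e_b&=P_\tau\nabla_b(\Delta^b\circ R_\alpha), &
\Gamma&=At-P_\tau\big((Y_t-Y_0)\circ R_\alpha\big).
\end{align*}
Here $\nabla_V^2$ is the Hessian. The vector $e_b$ is supported in $b$, and we
put $e=\sum_be_b$.

The Hessian of $At'^2/2-F_{t'}(R_\alpha h)$ in $(h,t')$ is positive
semidefinite. This property survives $P_\tau$ and the integration over $t'$.
Hence $X\ge0$, $\Gamma\ge0$ and
\begin{equation}
(e\cdot\zeta)^2\le(e\cdot Xe)\,\Gamma. \label{bog}
\end{equation}

Under $R_\alpha$ a mode acquires the factor $\exp(i\sum_bm_b\alpha_b)$. So
$e_b$ is the orthogonal projection of the $b$ component of $\zeta$ onto
functions of $\alpha_b$ alone with zero mean. This has three consequences.
First, $\Pi(e\cdot\zeta)=\Pi|e|^2$. Second, for $b\neq b'$, only modes in
which both tiles are active contribute to $\Pi(e_b\cdot Xe_{b'})$. In these
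terms we may replace $X$ by the matrix $X^{(2)}$ built from $F^{(2)}$. Third,
$\Pi(|e_b|^2|e_{b'}|^2)=\Pi|e_b|^2\,\Pi|e_{b'}|^2$ for $b\ne b'$. The
Cauchy--Schwarz inequality then gives
\[
\sum_{b\ne b'}\Pi(e_b\cdot Xe_{b'})\le\big(\Pi|X^{(2)}|^2\big)^{1/2}\,\Pi|e|^2 .
\]
For the diagonal terms, integrate one derivative by parts in $h'$. This
replaces $e_b\cdot\nabla$ by $e_b\cdot h'/\sqrt{1-\tau}$. Since
$|\nabla_bF|\le g|b|^{1/2}$,
\[
e_b\cdot Xe_b\le\frac{tg|b|^{1/2}}{\sqrt{1-\tau}}\,|e_b|^2 .
\]
Averaging the square root of (\ref{bog}) over $\alpha$ gives
$(\Pi|e|^2)^2\le\Pi(e\cdot Xe)\,\Pi\Gamma$. Therefore
\[
\Pi|e|^2\le\Big(\frac{tg|b|^{1/2}}{\sqrt{1-\tau}}
+\big(\Pi|X^{(2)}|^2\big)^{1/2}\Big)\,\Pi\Gamma .
\]

Now average over the disorder, using Cauchy--Schwarz once more. For every
$\alpha$ we have $\|\Gamma\|\le At+2\sigma=3\sigma$ and
$\|X^{(2)}\|\le t\,\omega(\tau)$, where
\[
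\omega(\tau)^2=\|P_\tau\nabla_V^2F^{(2)}\|^2
=\sum_{a_\nu\ge2}w_\nu\,n_V(n_V-1)\,\tau^{n_V-2}.
\]
Similarly $\|e\|^2=\sum_{a_\nu=1}w_\nu|e^{it(m,s)}-1|^2n_b\tau^{n_V-1}$.
Integration over $\tau$, with $t\sigma=E$, gives
\begin{equation}
\sum_{a_\nu=1}w_\nu|e^{it(m,s)}-1|^2\,\frac{n_b}{n_V}\le3E\,\Omega,\qquad
\Omega=2g|b|^{1/2}+\int_0^1\omega\,d\tau .
\label{single}
\end{equation}
To bound $\Omega$ we use $|b|=2^{-4p}|V|$ and
\[
\Big(\int_0^1\omega\,d\tau\Big)^2
\le\ln(1+2^p)\int_0^1(1-\tau+2^{-p})\,\omega^2\,d\tau
\le p\,\big(W_2+g^22^{-p}|V|\big).
\]
By (\ref{W}), $\Omega^2\le C|V|(\delta_j+g^2p2^{-p})$.

It remains to collect the terms of $\|\Delta\|^2$. Modes with $a_\nu=1$ give at
most $3E\Omega+4W_1$, by (\ref{single}). Modes with $a_\nu\ge2$ give at most
$4W_2$. Modes with $a_\nu=0$ have $(m,\bar s)=0$. By (\ref{freeze}) and
$|e^{i\theta}-1|^2\le2|\theta|$, they give at most $2t\varepsilon g^2|V|$. Thus
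(\ref{chord}) implies
\[
E^2\le C\big(\Omega^2+W_1+W_2+t\varepsilon g^2|V|\big).
\]
Together with (\ref{apriori}) and (\ref{W}), this proves (\ref{loss}).

\paragraph{Active boxes produce a force.}
On a fraction at least $c_0$ of the tiles, $|\bar s|\ge1/2$. Suppose such a tile
is the only active one. Because $m_b$ is a nonzero integer,
$|(m,\bar s)|\ge1/2$. By (\ref{freeze}), either $|(m,s)|\ge1/4$ or
$\varepsilon n_V\ge1/4$. The modes in which a given tile is active have weight
at least $|b|\Psi_{j-p}/2p$. Summing over these tiles and using (\ref{modes}),
\[
\frac{c_0|V|}{2p}\,\Psi_{j-p}\le W_2+16\sigma^2+4\varepsilon g^2|V| .
\]
Square this inequality, insert (\ref{W}) and (\ref{loss}), and use
$\delta_j\le2pg^2$. The result is a closed inequality for $\Psi$:
\begin{equation}
\Psi_{j-p}^2\le C_1p^2\,\big(\Psi_{j-p}-\Psi_j+p\,2^{-p}\big). \label{flow}
\end{equation}

\paragraph{Summation over scales.}
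If $\delta_j\le p2^{-p}$, then (\ref{flow}) gives
$\Psi_j\le\Psi_{j-p}\le Cp^{3/2}J^{-2}$. Otherwise it gives
$1/\Psi_j\ge1/\Psi_{j-p}+1/(2C_1p^2)$. Start from $\Psi_j\le2pg^2$ for $j<p$.
Induction in steps of $p$ yields
\begin{equation}
\Psi_j\le\frac{Cp^3}{j+p},\qquad0\le j\le J. \label{decay}
\end{equation}
Consider a range $j_0\le j<2j_0$, with $j_0\ge p$ and $j\le J$. The sum of the
$\delta_j$ over this range telescopes and is at most $Cp^4/j_0$. By
(\ref{loss}) and Cauchy--Schwarz, the sum of the $S_j$ over the range is at most
$Cp^2$. At most $p$ such ranges cover $p\le j\le J$. The levels $j<p$
contribute at most $Cgp$, by (\ref{apriori}). Hence $\sum_{j\le J}S_j\le Cp^3$.

Alternatively, $\sum_{p\le j\le J}\delta_j\le2p^2g^2$, and (\ref{loss}) gives
$\sum_{j\le J}S_j\le Cgp\sqrt J$. Inserting both bounds in (\ref{reduce})
completes the proof of (\ref{main}).

The same proof applies to $G^{-1}=c\hat q^2$ on a four-dimensional torus, with
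cubic boxes and $s=\prod_i\sin(\pi r_i/L)$. There too $|V|=L^4$, $A=C_0L^2$, and
shell $j$ contributes at most $CS_j$.

\section{Screened interactions}\label{screened}

For finite $\lambda$ we use a cubic lattice of side $2^M$, and shells defined by
$|q|$. Now $c_0\hat q^2\le G^{-1}\le C\hat q^2$ and $\Sigma\le C/\hat q^2$, so
$B^F$ is bounded. This is the three-dimensional elastic Bragg glass. We show
that for every pinning strength and large $|r|$,
\begin{equation}
B(r)\le CT+\exp\Big(C\sqrt{\ln|r|\,\ln\ln|r|}\Big). \label{zero}
\end{equation}
The roughness exponent is therefore zero. This is to be compared with the upper
bound $1/4$ obtained in \cite{dehp} for fixed boundary values.

Equations (\ref{sts})--(\ref{modes}) remain valid. Introduce the translation
invariant seminorm
\[
U(s)=\sum_\nu w_\nu|(m,s)| ,
\]
which obeys $U(\mathbf 1_b)\le g^2|b|$. Since $\|\Delta\|^2\le2tU(s)$,
inequality (\ref{chord}) gives
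\begin{equation}
\sigma^3\le16A\,U(s). \label{cube}
\end{equation}

Concavity also gives $Y_t-Y_0\le At$ for every $t\ge0$. This is the one-sided
bound familiar from the Burgers equation. For real numbers with $v'-v\le a$ and
$a\ge0$,
\[
(v'-v)^2\le2\,(v|v|-v'|v'|)+3a\,(|v|+|v'|).
\]
Indeed, if $v'\le v$ the first term on the right suffices. If $v'>v$, both
$(v'-v)^2$ and $v'|v'|-v|v|$ are at most $a(|v|+|v'|)$. As $Y_t$ and $Y_0$ have
the same distribution,
\[
2\sum_\nu w_\nu(m,s)^2\big(1-\cos t(m,s)\big)=\|Y_t-Y_0\|^2\le6At\sigma .
\]
Averaging over $0\le t\le4$ gives
\begin{equation}
\sum_{|(m,s)|\ge1/2}w_\nu(m,s)^2\le12A\sigma. \label{high}
\end{equation}

We next use integrality. For an integer $k$ and a real $\theta$,
\[
|k|\le2|k-\theta|+2\theta^2\,\mathbf 1_{|\theta|\ge1/2}.
\]
Take $k=m_V$ and $\theta=(m,s)$. With (\ref{high}) this gives
$U(\mathbf 1_V)\le2U(\mathbf 1_V-s)+24A\sigma$. By (\ref{cube}) and Young's
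inequality, $24A\sigma\le\frac12U(s)+CA^2$. Finally
$U(s)\le U(\mathbf 1_V)+U(\mathbf 1_V-s)$. For any set $V$ and any profile $s$
we conclude that
\begin{equation}
U(\mathbf 1_V)\le5\,U(\mathbf 1_V-s)+CA^2. \label{layer}
\end{equation}

For a cube $V$ of side $2^j$ put $\beta_j=4^{-j}U(\mathbf 1_V)$. Let $\chi$ be
supported in a cube of side $2^i$, with $|\chi|\le1$ and with slope at most
$C2^{-i}$ inside the cube. Telescope its averages over dyadic subcubes. This
writes $\chi$ as a combination of indicator functions, with $8^{i-l}$ cubes of
side $2^l$ and coefficients at most $C2^{l-i}$. Therefore
\begin{equation}
U(\chi)\le C4^i\sum_{l\le i}\beta_l. \label{haar}
\end{equation}

Let $p$ now be any large integer, and let $V$ have side $2^j$ with $p\le j<M$.
Apply (\ref{layer}) to $s_r=\min\{1,2^{p-j}\,\mathrm{dist}(r,V^c)\}$, for which
we may take $A=C2^{j+p}$. The function $\mathbf 1_V-s$ is supported in at most
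$6\cdot4^p$ cubes of side $2^{j-p}$, and (\ref{haar}) applies to its restriction
to each. Hence
\begin{equation}
\beta_j\le C_2\Big(4^p+\sum_{l\le j-p}\beta_l\Big). \label{delay}
\end{equation}
This also holds for $j<p$, because $\beta_j\le g^22^j$. With
$\gamma=2(\ln p)/p<1$ we have
$\sum_{l\le j-p}e^{\gamma l}\le e^{\gamma j}/(p\ln p)$. Once $p\ln p\ge2C_2$,
induction gives $\beta_j\le2C_24^pe^{\gamma j}$.

Now take $s=\prod_i\sin(\pi r_i/L)$ in a cube of side $L=2^j\ge2$. Then $A=CL$,
and $|s(q)|\ge c_0L^3$ in shell $j$. By (\ref{cube}) and (\ref{haar}),
\[
\frac1N\sum_{q\in\text{shell }j}G^2S\le\frac{C\sigma^2}{L^2}
\le C\Big(\sum_{l\le j}\beta_l\Big)^{2/3}
\le C\big((j+1)4^pe^{\gamma j}\big)^{2/3}.
\]
In (\ref{BP}) this shell carries a factor at most $C\min(1,4^{J-j})$, where now
$J=\lceil\log_2|r|\rceil$. The momenta $|q|>1/2$ contribute at most $Cg^2$, and
the thermal term at most $CT$. Summing gives
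$B^P\le CT+CJ^2(4^pe^{\gamma J})^{2/3}$. The choice
$p=\lceil\sqrt{J\ln J}\,\rceil$ proves (\ref{zero}).

\section{x-Ray spectrum and comparison with smectics A}

We return to the model of \cite{rocg}, with $\lambda=\infty$, Gaussian
$\rho_{\rm imp}$ and $g_r=g>0$. The symmetric satellite intensity is
proportional to the Fourier transform of
$C_{\rm d}(r)=\overline{\langle e^{i(\phi_r-\phi_0)}\rangle}$. As $\phi^F$ is
Gaussian and independent of $\varphi$, this function factorizes \cite{orignac}:
\[
C_{\rm d}=e^{-B^F/2}\,C^P,\qquad
C^P(r)=\overline{\langle\cos(\varphi_r-\varphi_0)\rangle}.
\]
The first factor is of order $[r]^{-2\kappa}$ and gives the smectic line shape.
From $\cos\theta\ge1-\theta^2/2$ and (\ref{main}),
\begin{equation}
1-C\big(T+g\sqrt J\ln J\big)\le C^P(r)\le1. \label{window}
\end{equation}
At low temperature and weak pinning, the smectic form thus holds with a small
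relative error as long as $\ln[r]\ll(g\ln g)^{-2}$.

At asymptotically large distances it does not. Let $\mathcal I(L)$ be the
fraction of the satellite weight in the window $[k]\le1/L$, with $L=2^j$. Let
$\mathcal I^F(L)$ be its value without pinning. We show that, for $\kappa<2$,
every $g>0$ and large $L$,
\begin{equation}
\mathcal I^F(L)\asymp L^{-2\kappa},\qquad
\frac{\mathcal I(L)}{\mathcal I^F(L)}\le C'\,\frac{(\ln\ln L)^3}{\ln L}.
\label{xray}
\end{equation}
Constants $C'$ may depend on $g$ and $T$. A logarithmic correction was
anticipated in \cite{orignac}. In marginal systems the variational method gives
the factor $(\ln L)^{-1}$. The renormalization group result, exponentiated in
the Gaussian approximation, gives $(\ln L)^{-\pi^2/9}$ \cite{cgl}.

Let $Z$ and $Z^P$ be independent random momenta with characteristic functions
$e^{-B^F/2}$ and $C^P$. Then $\mathcal I(L)=\Pr([Z+Z^P]\le1/L)$. We first prove
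that, for $j\ge2$,
\begin{equation}
\mu_j=\sup_k\,\Pr\big([Z^P-k]\le2^{-j}\big)\le C'\frac{(\ln j)^3}{j}.
\label{mu}
\end{equation}
Let $V$ be a box of level $j$. For $[q]\le1/L$ we have
$|\sum_Ve^{iq\cdot r}|\ge c_0|V|$. It therefore suffices to bound
$\overline{\langle O^2\rangle}$ for
\[
O=|V|^{-1}\sum_{r\in V}\cos(\varphi_r-k\cdot r-\theta),\qquad\theta=0,\ \pi/2 .
\]
Let $v$ be the unit vector with components
$v_r=|V|^{-1/2}\mathbf u(k\cdot r+\theta)$ in $V$. Then
$\partial_vF=-gL^2\langle O\rangle$. Gaussian integration by parts gives
$-\overline{\partial_v^2F}\le gL^2$. Hence the averaged thermal variance of $O$
is at most $T/(gL^2)$.

For the thermal mean, take $J=j$ and $p=\lceil4\log_2j\rceil$. We may assume that
$j$ is large enough for $p\le j$. Split $F=F^0+F^1$, where $F^0$ contains the
modes with no active tile. Then $\|F^1\|^2\le|V|\Psi_{j-p}/p$. The terms
$v\cdot\nabla_bF^0$ are mutually orthogonal, since $b$ is the only active tile in
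each. With (\ref{modes}) this gives $\|\partial_vF^0\|^2\le g^2|b|$.

Put $R=\sqrt{2p}$. By concavity in $h$,
\[
|\partial_vF(h)|\le R\max_\pm|F(h\pm v/R)-F(h)|.
\]
On the event $|v\cdot h|\le R$, a shift of at most $1/R$ along $v$ changes the
Gaussian density by a factor at most $e^{3/2}$. This event therefore contributes
at most $C(R^2\|F^1\|^2+\|\partial_vF^0\|^2)$ to $\|\partial_vF\|^2$. Its
complement has probability at most $2e^{-p}$, and $|O|\le1$. So
\[
\overline{\langle O\rangle^2}\le C\big(g^{-2}\Psi_{j-p}+2^{-4p}+e^{-p}\big),
\]
and (\ref{mu}) follows from (\ref{decay}).

By (\ref{Sigma}), $Z$ is a sum of Poisson jumps $q$ with intensities
$\Sigma(q)/N$. Enlarge shell $0$ to contain all $[q]>1/2$, and set $\mu_i=1$ for
$i<2$. The probability that shells $0,\dots,i-1$ contain no jump is of order
$2^{-2\kappa i}$. The case $i=j$ contributes at most $C2^{-2\kappa j}\mu_j$ to
$\mathcal I$.

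Suppose instead that the outermost occupied shell is $i<j$. Sum over the choice
of one jump $q$ in that shell. Its intensity is at most $C2^{4i}/N$, and the
other jumps remain Poisson. Call their sum $Z'$. At most $CN2^{-4j}$ values of
$q$ bring $q+Z'+Z^P$ into the window. None does unless
$[Z'+Z^P]\le2^{1-i}$. Thus
\[
\mathcal I(L)\le C2^{-2\kappa j}\mu_j
+C2^{-4j}\sum_{0\le i<j}2^{(4-2\kappa)i}\mu_{i-1}
\le C'L^{-2\kappa}\,\frac{(\ln j)^3}{j}.
\]
The same estimate with all $\mu_i=1$ gives $\mathcal I^F\le CL^{-2\kappa}$.
Conversely, fix a small $\epsilon$. With probability of order $L^{-2\kappa}$, no
jump has $[q]>\epsilon/L$. Given this event, the mean of $[Z]$ is at most
$C\epsilon/L$. Markov's inequality gives $\mathcal I^F\ge c_0L^{-2\kappa}$, which
completes the proof of (\ref{xray}).

Two questions remain open. The bounds (\ref{main}) and (\ref{zero}) do not reach
the predicted $\ln\ln r$ and $\ln r$. We also have no lower bound on $C^P$ beyond
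the range of (\ref{window}). The coefficient of the logarithm in $B(r)$ is thus
determined exactly, while the asymptotic x-ray weight is bounded only from above.

For blue bronze with 3\% vanadium, the estimate of \cite{rocg} is
$0.16\le\kappa\le0.8$. Equation (\ref{full}) shows that, within the unscreened
elastic model, this coefficient requires neither weak pinning nor a Gaussian
distribution of the dopant charges. It also lies in the range $\kappa<2$, where
(\ref{xray}) shows that the weight of the peak must eventually fall below the
pure smectic power law.

\end{document}
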